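\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\algrenewcommand\algorithmicrequire{\textbf{Input:}}
\algrenewcommand\algorithmicensure{\textbf{Output:}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newtheorem{example}{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\eps}{\varepsilon}

\title{Oblivious Row Reduction Applied to\\ Lossless Rank Dispersers over Small Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
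A lossless rank disperser is a list of $k\times r$ matrices such that every
$r\times k$ matrix of rank $r$ becomes invertible when multiplied by one of them.
We construct such a list of size $k\,r^{O(1)}$ in deterministic polynomial time
over every field, including $\F_2$, with an exponent that does not depend on the
field. Earlier constructions of this size need a field that grows with $r$.
Our method follows the leading positions of a row reduced basis through
$O(\log r)$ steps. Each step is taken from a fixed list of constant size, and one
of the choices lowers a defect function by a constant factor.
As consequences we obtain explicit $(n,r)$-universal sets of size
$2^r r^{O(1)}\log n$, and explicit strong $s$-blocking sets in
$\mathrm{PG}(k-1,q)$ of size $k\,s^{O(1)}q^s$ for every $q$.
\end{abstract}

\section{Introduction}

Many constructions in coding theory and derandomisation need to compress an unknown
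$r$-dimensional subspace of $\F^k$ into $\F^r$ without losing any dimension.
No single linear map does this for all subspaces, so one asks for a short list of
maps containing a good one for each subspace. Such a list is a \emph{lossless rank
disperser}. Over a finite field, $O(rk)$ random maps suffice. Explicit lists of
polynomial size were first found over large fields \cite{GR08,FS12}, recently over
non-prime fields of size $r^{O(1)}$ \cite{GRSZ26}, and then over all fields with
more than $r$ elements \cite{CDG26}. To our knowledge, it has remained open whether
explicit lists of polynomial size exist over any fixed finite field.

We answer this question. Over every field we construct a lossless rank disperser
of size $k\,r^{O(1)}$ (Theorem~\ref{thm:main}). Over $\F_2$ this gives
$(n,r)$-universal sets of size $2^r r^{O(1)}\log n$, improving the bound
$2^r r^{O(\log r)}\log n$ of Naor, Schulman and Srinivasan \cite{NSS95}.
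It also gives strong blocking sets that are optimal up to a factor polynomial in
the codimension, for every $q$.

The approach resembles the treatment of row reduction by Puchinger,
Rosenkilde, Li and Sidorenko \cite{PRLS17}. They describe a row space by the leading
positions of a basis in weak Popov form, measure progress by a defect, and reach a
desired form by a walk of small steps. Their steps are chosen by inspecting the
basis. We need a walk that is \emph{oblivious}: it transforms the columns, and each
step must come from a list that is fixed in advance. The goal of the walk is to put
the $r$ leading positions on the $r$ highest coordinates, since the projection onto
these coordinates is then invertible. We show that $O(\log k)$ steps with $O(1)$
choices each are enough, which gives $k^{O(1)}$ walks in total. A preliminary
compression makes the dependence on $k$ linear.

Section~\ref{ssec:related} discusses earlier work, and Section~\ref{sec:prelim}
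fixes notation. Section~\ref{sec:problems} states the problems and the final
results, and reduces them to the existence of the walk. Section~\ref{sec:raise}
shows how a bounded number of matrices can raise most leading positions in an
interval. Section~\ref{sec:walk} assembles the walk.

\subsection{Related Work}\label{ssec:related}

Gabizon and Raz \cite{GR08} introduced lists of this kind, and the parameters were
improved in \cite{FS12}. See \cite{FG15} for the relations to subspace designs and
dimension expanders. These constructions evaluate a matrix of polynomials at many
points, and the field has to outgrow the degree of a determinant. Passing to an
extension field removes this requirement, but the output then has a logarithmic
factor more than $r$ coordinates.

Guo, Raj, Shangguan and Zhang \cite{GRSZ26} used function fields to make the field
size independent of $k$. Their parameters are near-optimal for non-prime
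$q\ge r^{O(1)}$, and weaker for the remaining fields. Cohen, Doron and Goldgraber
\cite{CDG26} obtained dispersers of size $O(r^5kq^8)$ for every prime power $q>r$.
In those ranges the known exponents of $r$ are much smaller than ours. Our
contribution is a polynomial bound with no condition on the field.
The preliminary compression in Lemma~\ref{lem:compress} is not new in substance:
it is the argument of \cite{GR08}, carried out in a function field as in
\cite{GRSZ26}. The passage from dispersers to strong blocking sets is also known
\cite{FSz16,GRSZ26}.

The weak Popov form is due to Mulders and Storjohann \cite{MS03}. The paper
\cite{PRLS17} develops it over skew polynomial rings, together with the
orthogonality defect and weak Popov walking. We need the form only for matrices of
degree zero, so skew multiplication plays no role here. Our defect is analogous to
the orthogonality defect but is a different function.

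The one deep result in the analysis of the walk is the construction of monotone
expanders by Bourgain and Yehudayoff \cite{BY13}. Dvir and Shpilka \cite{DS11}
observed that leading positions turn monotone expanders into dimension expanders;
see also \cite{DW10}. The idea of sorting approximately with expanders, and
correcting the misplaced items at all scales in parallel, comes from sorting and
selection networks \cite{AKS83,Pip91}. Switching networks have also been used to
precondition matrices \cite{CEKSTV02}, with a separate random value for each switch.
In our walk, all the intervals treated in one step share a single choice.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\F$ is an arbitrary field and $\F_0$ is its prime field. Vectors are
rows, and matrices act on the right. An integer matrix is read over $\F$ through the
map $\Z\to\F$, so the matrices in $\GL_n(\Z)$ are invertible over every field.
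Lists may contain repetitions. A list is \emph{explicit} if it can be computed in
deterministic time polynomial in its length and in the dimensions of its matrices.

\subsection{Leading Positions}

The coordinates of a vector are called \emph{positions}. They are totally ordered,
and are numbered $0,\dots,n-1$ unless stated otherwise.

\begin{definition}
The \emph{leading position} $\LP(v)$ of a non-zero vector $v$ is the highest position
at which $v$ is non-zero. A matrix over $\F$ is in \emph{weak Popov form} if its
non-zero rows have distinct leading positions. For a subspace $W$, put
$\LP(W)=\{\LP(v): v\in W,\ v\neq0\}$.
\end{definition}

Every subspace has a basis in weak Popov form: whenever two rows share a leading
position, cancel that entry in one of them.

\begin{lemma}\label{lem:lp}
We have $|\LP(W)|=\dim W$. More generally, the number of elements of $\LP(W)$ among
the $a$ lowest positions is the dimension of the space of vectors in $W$ that are
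supported on those positions.
\end{lemma}

\begin{proof}
Take a basis in weak Popov form. The leading position of a non-trivial combination
of its rows is the highest leading position of a row that is used.
\end{proof}

For an interval $I$ of positions, let $W_I\subseteq\F^I$ consist of the restrictions
to $I$ of those vectors of $W$ that vanish at all positions above $I$.
The next lemma allows us to work on many intervals at once.

\begin{lemma}\label{lem:local}
Partition the positions into intervals, and let $G$ be block diagonal with an
invertible block $G_I$ on each interval $I$. Then for each $I$,
\[
 \LP(W)\cap I=\LP(W_I)\qquad\text{and}\qquad \LP(WG)\cap I=\LP(W_IG_I).
\]
In particular, $G$ preserves the number of leading positions in each interval, and
it does not change them on an interval where $G_I$ is the identity.
\end{lemma}

\begin{proof}
The first identity is immediate from the definitions. A vector $v$ vanishes above
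$I$ if and only if $vG$ does. Hence $(WG)_I=W_IG_I$, which gives the second.
\end{proof}

\subsection{Monotone Expanders and Function Fields}

We use two published results. A \emph{monotone map} on $[m]=\{0,\dots,m-1\}$ is a
strictly increasing map from a subset of $[m]$ to $[m]$. For a set $\Psi$ of monotone
maps and $S\subseteq[m]$, let $\Psi(S)$ be the set of all defined values $\psi(i)$
with $\psi\in\Psi$ and $i\in S$.

\begin{theorem}[\cite{BY13}]\label{thm:by}
There are absolute constants $c_0\in(0,1]$ and $d_0$ such that for every $m$ there is
a set $\Psi$ of at most $d_0$ monotone maps on $[m]$, computable in time $m^{O(1)}$,
with $|\Psi(S)|\ge(1+c_0)|S|$ whenever $|S|\le m/2$.
\end{theorem}

For bounded $m$ one can take all translations, so no lower bound on $m$ is needed.
The second result is used only to make the size linear in $k$.

\begin{theorem}[\cite{GS96,SAKSD01}]\label{thm:tower}
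Let $\ell$ be a prime power and $u\ge1$. There is a function field with full constant
field $\F_{\ell^2}$ and genus $g\le\ell^u$, where $g=0$ if $u=1$, that has a rational
place $P_\infty$ and $\ell^u(\ell-1)$ further rational places. For
$a<\ell^u(\ell-1)$, a generator matrix of the code obtained by evaluating
$\mathcal L(aP_\infty)$ at these places is computable in deterministic time
$\ell^{O(u)}$.
\end{theorem}

\section{Rank Dispersers and Covering Problems}\label{sec:problems}

\subsection{Lossless Rank Dispersers}

\begin{problem}[Lossless rank disperser]\label{prob:disp}
Given $1\le r\le k$, find a list $\mathcal E$ of matrices in $\F^{k\times r}$ such
that for every $V\in\F^{r\times k}$ of rank $r$, the matrix $VE$ is invertible for
some $E\in\mathcal E$.
\end{problem}

Equivalently, for each $r$-dimensional $W\subseteq\F^k$, some $E\in\mathcal E$ is
injective on $W$. We derive a solution from the following theorem, which is proved
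in Sections~\ref{sec:raise} and~\ref{sec:walk}.

\begin{theorem}[Oblivious row reduction]\label{thm:walk}
There is an absolute constant $C$ such that for every power of two $N$ there is an
explicit list $\mathcal G_N$ of $O(N^C)$ matrices in $\GL_{2N}(\Z)$ with the following
property. For every field $\F$ and every $N$-dimensional $W\subseteq\F^{2N}$, there
is $G\in\mathcal G_N$ such that $\LP(WG)$ consists of the $N$ highest positions.
\end{theorem}

The first lemma removes the restriction to half-dimensional subspaces.

\begin{lemma}\label{lem:pad}
For $1\le r\le k$, Problem~\ref{prob:disp} has an explicit solution of size $O(k^C)$
with entries in $\F_0$.
\end{lemma}

\begin{proof}
Let $N$ be the least power of two with $N\ge k$, and write
$\F^{2N}=\F^k\oplus\F^{N-r}\oplus\F^{N+r-k}$. For $G\in\mathcal G_N$, take its $N$
highest columns, and split this $2N\times N$ matrix accordingly into three blocks of
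rows $E_1,E_2,E_3$. Discard $G$ if $E_2$ has rank less than $N-r$ over $\F_0$.
Otherwise compute $\Pi\in\F_0^{N\times r}$ whose left kernel is the row space of
$E_2$, and output $E_1\Pi$.

Let $W\subseteq\F^k$ have dimension $r$. Then $W'=W\oplus\F^{N-r}\oplus0$ has
dimension $N$. Choose $G$ for $W'$ by Theorem~\ref{thm:walk}. By Lemma~\ref{lem:lp},
the map $(v,y)\mapsto vE_1+yE_2$ is injective on $W\oplus\F^{N-r}$. In particular $G$
is not discarded. If $v\in W$ and $vE_1\Pi=0$, then $vE_1+yE_2=0$ for some $y$, and
so $v=0$.
\end{proof}

The second lemma shrinks the ambient space to a dimension that depends only on $r$.

\begin{lemma}\label{lem:compress}
For $1\le r\le k$ there are $k'$ with $r\le k'\le2r\lceil\log_2 8r\rceil$ and an
explicit list of at most $18r^3k$ matrices in $\F_0^{k\times k'}$, such that for every
$r$-dimensional $W\subseteq\F^k$ one of them is injective on $W$.
\end{lemma}

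\begin{proof}
Let $p$ be the characteristic. We first choose a function field of genus
$g\le8r^2k$ over an extension $\F_1$ of $\F_0$, with a rational place $P_\infty$ and
more than $a:=2gr+r^2k$ other rational places.

If $p=0$ or $p>r^2k$, take the rational function field over $\F_1=\F_0$.
Otherwise let $\ell$ be the least power of $p$ with $\ell\ge8r$, let $u\ge1$ be least
with $\ell^{u+1}\ge8r^2k$, and apply Theorem~\ref{thm:tower} with
$\F_1=\F_{\ell^2}$. Minimality of $u$ gives $g\le8r^2k$. Also
$a\le\ell^{u+1}/4+\ell^{u+1}/8<\ell^u(\ell-1)$, and $\ell^{u+1}=k^{O(1)}$.
In both cases $e:=[\F_1:\F_0]\le2\lceil\log_2 8r\rceil$.

For $1\le i\le r$ and $0\le j<k$, choose $f_{j,i}$ whose only pole is at $P_\infty$
and has order exactly $2g+ij$. Such functions exist by the Riemann--Roch theorem. In
the first case they are monomials. In the second case their values are found by
comparing the codes of two consecutive Riemann--Roch spaces.
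Let $A=(f_{j,i})$, a $k\times r$ matrix.

Take a basis $V$ of $W$ in weak Popov form, with leading positions
$p_1<\dots<p_r$, and extend the constants to a field containing $\F$ and $\F_1$.
Entry $(h,i)$ of $VA$ has pole order exactly $2g+ip_h$. The term of $\det(VA)$
belonging to a permutation $\pi$ thus has pole order $2gr+\sum_i ip_{\pi(i)}$. By the
rearrangement inequality, only the identity attains the maximum. So $\det(VA)$ is
non-zero and has at most $a$ zeros. Among any $a+1\le18r^3k$ of the chosen places
there is therefore a place $P$ such that $A(P)$ is injective on $W$.

For each of these $a+1$ places, write $A(P)=\sum_{h=1}^e\omega_hA_h$, where the
$\omega_h$ form a basis of $\F_1/\F_0$ and $A_h\in\F_0^{k\times r}$. Output
$(A_1\mid\dots\mid A_e)$, so that $k'=re$. A vector annihilated by this matrix is
annihilated by $A(P)$.
\end{proof}

\begin{algorithm}[h]
\caption{Solve Problem~\ref{prob:disp}}\label{alg:main}
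\begin{algorithmic}[1]
\Require Integers $1\le r\le k$ and the characteristic of $\F$.
\Ensure A lossless rank disperser with entries in $\F_0$.
\State Compute the list $\mathcal A\subseteq\F_0^{k\times k'}$ of Lemma~\ref{lem:compress}.
\State Compute the list $\mathcal E'\subseteq\F_0^{k'\times r}$ of Lemma~\ref{lem:pad} for the parameters $r,k'$.
\State \Return all products $AE'$ with $A\in\mathcal A$ and $E'\in\mathcal E'$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
There is an absolute constant $C'$ such that, for every field $\F$ and all
$1\le r\le k$, Algorithm~\ref{alg:main} solves Problem~\ref{prob:disp} with
$O(k\,r^{C'})$ matrices. It runs in deterministic time polynomial in $k$ and in the
bit length of the characteristic.
\end{theorem}

\begin{proof}
Some $A$ is injective on $W$, and some $E'$ is injective on $WA$. The number of
products is at most $18r^3k\cdot O\big((2r\lceil\log_2 8r\rceil)^C\big)$.
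\end{proof}

\subsection{Universal Sets and Strong Blocking Sets}

\begin{problem}[Universal set]\label{prob:univ}
Given $1\le r\le n$ with $n\ge2$, find $\mathcal U\subseteq\F_q^n$ whose projection
onto any $r$ coordinates is all of $\F_q^r$.
\end{problem}

\begin{corollary}
Problem~\ref{prob:univ} has a solution of size $O(q^r r^{C'+1}\log n)$, computable in
deterministic time polynomial in $q^r$ and $n$.
\end{corollary}

\begin{proof}
Let $e=\lceil\log_qn\rceil$ and choose distinct $\alpha_1,\dots,\alpha_n\in\F_{q^e}$.
Expand $h_j=(1,\alpha_j,\dots,\alpha_j^{r-1})$ as a vector in $\F_q^{re}$. Any $r$ of
these vectors are linearly independent, by the Vandermonde determinant. Take
$\mathcal E$ from Theorem~\ref{thm:main} with $k=re$, and let $\mathcal U$ consist of
the words $(h_jEy^{T})_{j=1}^n$ with $E\in\mathcal E$ and $y\in\F_q^r$. For $r$ given
coordinates, let $V$ have the corresponding $h_j$ as rows. For some $E$ the matrix
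$VE$ is invertible, and then $VEy^T$ takes every value.
\end{proof}

For $q=2$ and $2\le r\le n/2$, every solution has size $\Omega(2^r\log n)$
\cite{KS73}. The corollary is thus optimal up to the factor $r^{O(1)}$.

\begin{problem}[Strong blocking set]\label{prob:block}
Given $1\le s<k$, find a set of points of $\mathrm{PG}(k-1,q)$ such that every
subspace of codimension $s$ is spanned by the points of the set that it contains.
\end{problem}

\begin{corollary}
For every prime power $q$, Problem~\ref{prob:block} has a solution of size
$O(k\,s^{C'}q^s)$, computable in deterministic time polynomial in $k$ and $q^s$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with $r=s+1$, and take all points in the column spaces
of the matrices $E$. Each $E$ contributes at most $2q^s$ points. Suppose that the
chosen points in a subspace $\Sigma\subseteq\F_q^k$ of codimension $s$ do not span it.
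Then they lie in some $\Sigma'\subset\Sigma$ of codimension $s+1$ in $\F_q^k$. Let the
rows of $V$ be a basis of $\Sigma'^\perp$, and choose $E$ with $VE$ invertible. The
column space of $E$ has dimension $s+1$ and meets $\Sigma'$ trivially. It meets
$\Sigma$ non-trivially by a dimension count, which is a contradiction.
\end{proof}

Every subspace of codimension $s$ must contain $k-s$ points of the set, and a point
lies in less than a $q^{-s}$ fraction of these subspaces. So every solution has at
least $(k-s)q^s$ points. Since $k\le(s+1)(k-s)$, the corollary is optimal up to the
factor $s^{O(1)}$.

\section{Raising the Leading Positions}\label{sec:raise}

In this section we build lists of constant length which, on average, move most
leading positions of a subspace close to the top. It is important that the error is
bounded relative to the dimension of the subspace, however small that is.

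\subsection{Dimension Expansion}

The following is the observation of \cite{DS11}, in the form that we need.

\begin{lemma}\label{lem:exp}
For all $\mu\ge1$ and $\eta\in(0,1)$ there is $d$ such that for every $m$ there is an
explicit list $\mathcal B$ of $d$ matrices in $\{0,1\}^{m\times m}$, containing the
zero matrix, such that over every field and for every subspace $K\subseteq\F^m$,
\[
 \dim\sum_{B\in\mathcal B}KB\ \ge\ \min\{\mu\dim K,\ (1-\eta)m\}.
\]
\end{lemma}

\begin{proof}
Add the identity and all inverses to the set $\Psi$ of Theorem~\ref{thm:by}. If
$|S|>m/2$, then $T=[m]\setminus\Psi(S)$ has size less than $m/2$, and $\Psi(T)$ is
disjoint from $S$. Hence $(1+c_0)|T|\le m-|S|$. An application of $\Psi$ therefore
enlarges a set of size at most $m/2$ by a factor $1+c_0$, and shrinks the complement
of any larger set by the same factor. For a suitable $h=h(\mu,\eta)$, the set
$\Psi^h$ of $h$-fold compositions thus satisfies
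$|\Psi^h(S)|\ge\min\{\mu|S|,(1-\eta)m\}$ for all $S$.

For $\psi\in\Psi^h$, let $B_\psi$ send the unit vector $e_i$ to $e_{\psi(i)}$ if
$\psi(i)$ is defined, and to zero otherwise. Since $\psi$ is increasing,
$\LP(vB_\psi)=\psi(\LP(v))$ whenever the right side is defined. So the leading
positions of $\sum_\psi KB_\psi$ include $\Psi^h(\LP(K))$, and Lemma~\ref{lem:lp}
gives the bound. Finally append zero matrices to make the length independent of $m$.
\end{proof}

\subsection{Clearing One Block}

Divide the positions into $b$ blocks of equal size. An average block contains
$\dim(W)/b$ leading positions. We show that the lowest block can be made to contain
an arbitrarily small fraction of this number.

\begin{lemma}\label{lem:block}
For all $\beta,\delta\in(0,1)$ there are integers $d,b_0\ge2$ with the following
property. Let $b\ge b_0$, $m\ge1$ and $bm\le n<(b+1)m$. There is an explicit list of
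$d^{\,b-1}$ matrices in $\GL_n(\Z)$ such that, for every field and every
$W\subseteq\F^n$ of dimension $w\le(1-\beta)bm$, a uniformly random member $G$
satisfies
\[
 \Ex\,\big|\LP(WG)\cap[m]\big|\ \le\ \delta w/b .
\]
\end{lemma}

\begin{proof}
Take $\mathcal B$ and $d$ from Lemma~\ref{lem:exp} with $\mu=1+4/\delta$ and
$\eta=\beta/4$. Write a vector as $v=(v_0,\dots,v_{b-1},v_b)$, from the lowest
positions to the highest. Here $v_0,\dots,v_{b-1}\in\F^m$, and $v_b$ holds the
remaining positions. For independent uniform $B_1,\dots,B_{b-1}\in\mathcal B$, define
\[
 vG=(v_0,\ v_1-v_0B_1,\ \dots,\ v_{b-1}-v_0B_{b-1},\ v_b).
\]
This matrix is unitriangular. We may assume $w>0$. For $0\le l<b$, put
\begin{align*}
 K_l&=\{x\in\F^m:\ \text{some }v\in W\text{ has }(v_0,\dots,v_l)=(x,xB_1,\dots,xB_l)\},\\
 W_l&=\{v_l:\ v\in W,\ v_0=\dots=v_{l-1}=0\}.
\end{align*}
Then $K_0\supseteq K_1\supseteq\cdots$ and $\dim K_0\le w$. If $v\in W$ and $vG$ is
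supported on the lowest block, then $v$ is determined by $v_0$, and $v_0\in K_{b-1}$.
By Lemma~\ref{lem:lp}, it suffices to bound $\Ex\dim K_{b-1}$.

The spaces $W_l$ do not depend on the random choices, and $\sum_l\dim W_l\le w$.
Call $l\in\{1,\dots,b-1\}$ \emph{light} if $\dim W_l\le w/((1-\beta/2)b)$. At least
$\beta b/2-1$ indices are light. For a light index,
\begin{equation}\label{eq:light}
 \dim W_l\le 2w/b\qquad\text{and}\qquad \dim W_l\le(1-\beta/2)m,
\end{equation}
where the second bound uses $1-\beta\le(1-\beta/2)^2$.

Fix a light $l$ and condition on $B_1,\dots,B_{l-1}$. Put $K=K_{l-1}$ and
$\kappa=\dim K$. For $x\in K$, the vectors $v\in W$ that witness $x\in K$ have their
blocks $v_l$ in a single coset $\varphi(x)$ of $W_l$, and they fill this coset. The
map $\varphi:K\to\F^m/W_l$ is linear. Writing $\bar B:K\to\F^m/W_l$ for the map
induced by a matrix $B$, we have
\[
 K_l=\ker(\bar B_l-\varphi).
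\]

Let $\theta=\delta w/(2b)$, and suppose first that $\kappa\ge\theta$. By
\eqref{eq:light}, $\dim W_l\le(\mu-1)\kappa$. By Lemma~\ref{lem:exp} and
\eqref{eq:light}, the images of the maps $\bar B$ with $B\in\mathcal B$ span a space
of dimension at least $\min\{\kappa,\beta m/4\}\ge\beta\kappa/4$. So some
$B^*\in\mathcal B$ has $\operatorname{rank}\bar B^*\ge\beta\kappa/(4d)$. Now
\[
 \operatorname{rank}(\bar B^*-\varphi)+\operatorname{rank}(0-\varphi)\ \ge\ \operatorname{rank}\bar B^*,
\]
so one of the two choices $B_l=B^*$ and $B_l=0$ lowers the dimension by at least
$\beta\kappa/(8d)$. That choice is made with probability at least $1/d$, and no choice
raises the dimension. With $c=\beta/(8d^2)$, we get
\[
 \Ex[\dim K_l\mid B_1,\dots,B_{l-1}]\ \le\ (1-c)\kappa+c\theta .
\]
This inequality also holds when $\kappa<\theta$, because $\dim K_l\le\kappa$.

Apply it at each light index, and use $K_l\subseteq K_{l-1}$ at the others. The
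result is
\[
 \Ex\dim K_{b-1}\ \le\ (1-c)^{\beta b/2-1}w+\theta .
\]
As $c$ does not depend on $b$, we can choose $b_0$ such that
$(1-c)^{\beta b/2-1}\le\delta/(2b)$ for all $b\ge b_0$. This proves the lemma.
\end{proof}

\subsection{Clearing an Interval}

\begin{proposition}\label{prop:sort}
For every $\eps\in(0,1)$ there are integers $J$ and $n_0$ with the following property.
Let $n\ge n_0$, and let $t$ be an integer with $\eps n\le t\le n$. There is an explicit
list of exactly $J$ matrices in $\GL_n(\Z)$ such that, for every field and every
$W\subseteq\F^n$ of dimension $w\le t-\eps n$, a uniformly random member $G$ satisfies
\[
 \Ex\,\big|\LP(WG)\cap[n-t]\big|\ \le\ \eps w .
\]
\end{proposition}

\begin{proof}
Take $d$ and $b_0$ from Lemma~\ref{lem:block} with $\beta=\eps/2$ and
$\delta=\eps^2/2$. Put $n_0=\lceil4b_0/\eps\rceil$ and
$m=\lfloor\eps n/(2b_0)\rfloor$. Then $m\ge1$, $m\le\eps n/2$ and $n/m\le n_0$.

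For $i=0,1,\dots$, as long as $n-im>t$, apply a fresh random matrix from
Lemma~\ref{lem:block} to the interval $I_i=\{im,\dots,n-1\}$, and the identity to the
positions below it. We use block size $m$ and $b_i=\lfloor(n-im)/m\rfloor$ blocks.
Let $G$ be the product of these matrices. There are at most $n/m$ steps, since
$t\ge m$.

We check the hypotheses of Lemma~\ref{lem:block}. First,
$b_i\ge\eps n/m-1\ge\eps n/(2m)\ge b_0$. Second, $b_im>t-m\ge t-\eps n/2$, and hence
\[
 w\ \le\ b_im-\eps n/2\ \le\ (1-\beta)b_im .
\]
The subspace that the current space induces on $I_i$ has dimension at most $w$. By
Lemmas~\ref{lem:local} and~\ref{lem:block}, step $i$ leaves in expectation at most
$\delta w/b_i$ leading positions in $\{im,\dots,(i+1)m-1\}$. Later steps do not change
them. These blocks cover $[n-t]$, so the expected total is at most
\[
 \frac nm\cdot\delta w\cdot\frac{2m}{\eps n}=\eps w .
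\]
The number of choices is a power of $d$ with exponent at most $n_0^2$. Repeating all
members equally often gives a list of length $J=d^{\,n_0^2}$.
\end{proof}

\section{An Oblivious Walk}\label{sec:walk}

We now prove Theorem~\ref{thm:walk}. Let $N$ be a power of two, and number the $2N$
positions as $-N<\dots<-1<1<\dots<N$. All subspaces $W\subseteq\F^{2N}$ in this section
have dimension $N$. The goal is to make all leading positions positive.

\subsection{The Defect}

\begin{definition}
A position $p$ is a \emph{stray} of $W$ if either $p<0$ and $p\in\LP(W)$, or $p>0$ and
$p\notin\LP(W)$. The \emph{level} of $p$ is $j=\lceil\log_2|p|\rceil$, and its
\emph{weight} is $2^j$. The \emph{defect} $\Delta(W)$ is the total weight of the
strays of $W$.
\end{definition}

For $1\le j\le\log_2N$ there are $2^{j-1}$ positions of level $j$ on each side.
We always have $\Delta(W)\le2N^2$, and the goal is $\Delta(W)=0$.

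\begin{example}
Let $N=4$ and $\LP(W)=\{-3,-1,2,4\}$. The strays are $-3,-1,1,3$, so
$\Delta(W)=4+1+1+4=10$.
\end{example}

Proposition~\ref{prop:sort} is suited to negative strays. Duality lets us treat the
positive ones in the same way. Let $R$ be the permutation matrix of $p\mapsto-p$, and
put $W^*=W^\perp R$ and $G^*=R(G^{-1})^{T}R$.

\begin{lemma}\label{lem:dual}
A position $p$ is a stray of $W$ if and only if $-p$ is a stray of $W^*$. In particular
$\Delta(W^*)=\Delta(W)$. Moreover, $(WG^*)^*=W^*G$ for every $G\in\GL_{2N}(\Z)$.
\end{lemma}

\begin{proof}
If the highest non-zero position of $v\in W$ equalled the lowest non-zero position of
$u\in W^\perp$, then their inner product would be non-zero. So $\LP(W)$ and
$-\LP(W^*)$ are disjoint. Both have size $N$, hence they are complementary, and the
first claim follows. For the last claim, use $(WH)^\perp=W^\perp(H^{-1})^T$ with
$H=G^*$, for which $(H^{-1})^T=RGR$.
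\end{proof}

\subsection{One Step of the Walk}

Suppose that $\Delta(W)\le D$. At distances well beyond $\sqrt D$ from the centre the
strays are sparse. If they carry a fair share of $D$, we move them inwards, at all
levels simultaneously. Otherwise almost nothing is misplaced outside a central
window, and it is enough to sort this window approximately.

\begin{proposition}\label{prop:step}
There are absolute integer constants $D_0$ and $J$ with the following property. For
every rational $D$ with $D_0\le D\le2N^2$ there is an explicit list $\mathcal H_{N,D}$
of $5J$ matrices in $\GL_{2N}(\Z)$ such that, for every field and every $W$ with
$\Delta(W)\le D$, some $H\in\mathcal H_{N,D}$ satisfies
\[
 \Delta(WH)\ \le\ \tfrac{255}{256}\,D .
\]
\end{proposition}

\begin{proof}
Take $J$ and $n_0$ from Proposition~\ref{prop:sort} with $\eps=2^{-10}$, and put
$D_0=\max\{2^{22},4n_0^2\}$. Let $X=2^h$ be the smaller of $N$ and the least power of
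two that is at least $2\sqrt D$. Then
\[
 \sqrt D/2\le X\le4\sqrt D,\qquad X\ge n_0 .
\]
Put $y=D/(32X)$ and $u=\lceil2y\rceil$. The bounds on $X$ give
$2\le X/512\le y\le X/8$, and hence $u\le X$.

The list consists of the following matrices.
\begin{itemize}
\item \emph{Outer matrices.} For $h<j\le\log_2N$, let $I_j$ be the interval of negative
positions of levels $j-1$ and $j$. Its length is $n_j=3\cdot2^{j-2}\ge X$, and the
positions of level $j$ form its lowest two thirds. Choose a parity and an index
$i\le J$. On each $I_j$ with $j$ of that parity, use the $i$th matrix of
Proposition~\ref{prop:sort} for $n=n_j$ and $t=n_j/3$. These intervals are disjoint.
Use the identity elsewhere. This gives $2J$ matrices.
\item \emph{Dual outer matrices.} These are the $2J$ matrices $H^*$, where $H$ is outer.
\item \emph{Central matrices.} On the window $\{p:|p|\le X\}$, use a matrix of
Proposition~\ref{prop:sort} for $n=2X$ and $t=X+u$. Use the identity elsewhere. This
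gives $J$ matrices.
\end{itemize}
Let $\Delta_{\mathrm{out}}$ be the total weight of the strays of $W$ with $|p|>X$.

\medskip\noindent\emph{Case 1: $\Delta_{\mathrm{out}}\ge D/16$.}
Then $X<N$, and so $D\le X^2/4$. We may assume that the negative strays carry at least
half of $\Delta_{\mathrm{out}}$. Indeed, otherwise this holds for $W^*$, and an outer
matrix $H$ that works for $W^*$ gives $\Delta(WH^*)=\Delta(W^*H)$ by
Lemma~\ref{lem:dual}.

Let $s_j$ be the number of negative strays of level $j$. For one of the two parities,
\[
 \sum_j2^js_j\ \ge\ D/64,
\]
where here and below $j>h$ runs over that parity. The space $W_{I_j}$ has dimension
$w_j=s_{j-1}+s_j$. Each stray in $I_j$ has weight at least $2^{j-1}\ge X$, so
\[
 w_j\ \le\ \frac{D}{2^{j-1}}\ \le\ 2^{j-3}\ =\ \frac{n_j}6\ \le\ \frac{n_j}{3}-\eps n_j .
\]
Thus Proposition~\ref{prop:sort} applies on every $I_j$.

Choose the common index $i$ uniformly at random. By Lemma~\ref{lem:local}, the interval
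$I_j$ still contains $w_j$ strays afterwards, and in expectation at most $\eps w_j$ of
them have level $j$. Its weight was $2^{j-1}(w_j+s_j)$, and its expected new weight is
at most $2^{j-1}(w_j+\eps w_j)$. The strays outside these intervals do not change.
Since $\sum_j2^{j-1}w_j\le D$, linearity of expectation gives
\[
 \Ex\,\Delta(WH)\ \le\ \Delta(W)-\sum_j2^{j-1}s_j+\eps\sum_j2^{j-1}w_j
 \ \le\ D-\frac D{128}+\frac{D}{1024}\ \le\ \frac{255}{256}D .
\]
Some index $i$ does at least as well as the average.

\medskip\noindent\emph{Case 2: $\Delta_{\mathrm{out}}<D/16$.}
A stray outside the window has weight at least $2X$, so there are fewer than $y$ of
them. Let $w$ be the number of leading positions in the window. As $\dim W=N$, the
difference $w-X$ is the number of positive strays outside the window minus the number
of negative ones. Hence $|w-X|<y$, and
\[
 t-w\ >\ u-y\ \ge\ y\ \ge\ X/512\ =\ \eps n .
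\]
By Proposition~\ref{prop:sort} and Lemma~\ref{lem:local}, some central matrix $H$
leaves at most $\eps w\le\eps n\le y$ leading positions in $\{-X,\dots,-u-1\}$. The
number $a$ of negative strays of $WH$ in the window is then at most $u+y$. The window
still contains $w$ leading positions, so it contains $X-(w-a)<a+y$ positive strays.
Altogether it contains at most $2u+3y\le7y+2\le8y$ strays, each of weight at most $X$.
The strays outside the window do not change, and therefore
\[
 \Delta(WH)\ \le\ 8yX+\Delta_{\mathrm{out}}\ <\ D/4+D/16 . \qedhere
\]
\end{proof}

\subsection{The Complete Walk}

Algorithm~\ref{alg:walk} lists all sequences of steps, and finishes each with a
permutation of a window of bounded size.

\begin{algorithm}[h]
\caption{Oblivious walk}\label{alg:walk}
\begin{algorithmic}[1]
\Require A power of two $N$.
\Ensure The list $\mathcal G_N$ of Theorem~\ref{thm:walk}.
\State $\mathcal G\gets$ the list containing only the identity matrix; \ $D\gets2N^2$.
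\While{$D\ge D_0$}
  \State $\mathcal G\gets$ all products $GH$ with $G\in\mathcal G$ and $H\in\mathcal H_{N,D}$.
  \State $D\gets\frac{255}{256}D$.
\EndWhile
\State $X\gets\min\{N,D_0\}$.
\State \Return all $GP$, where $G\in\mathcal G$ and $P$ permutes the positions with $|p|\le X$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
Fix $\F$ and $W$. By Proposition~\ref{prop:step}, the following is a loop invariant of
Algorithm~\ref{alg:walk}: some $G\in\mathcal G$ has $\Delta(WG)\le D$. After the loop,
some $G$ thus has $\Delta(WG)<D_0$. The weight of a position $p$ is at least $|p|$, so
all strays of $WG$ lie in $I=\{p:|p|\le X\}$. Consequently $(WG)_I$ has dimension $X$.

This space projects bijectively onto some $X$ of the $2X$ positions of $I$. Let $P$
move those to the positive positions of $I$. Then $(WG)_IP$ contains no non-zero vector
supported on the negative positions. By Lemmas~\ref{lem:lp} and~\ref{lem:local}, the
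space $WGP$ has no strays.

The loop runs at most $1+256\ln(2N^2)$ times, so the output has at most
\[
 (5J)^{1+256\ln(2N^2)}\,(2D_0)!\ =\ O(N^C)
\]
members, for an absolute constant $C$. Each member is a product of $O(\log N)$ matrices
with entries in $\{0,\pm1\}$. This includes the dual steps, since the inverse of a
matrix from Lemma~\ref{lem:block} is obtained by negating the $B_l$. The list is
therefore computed in time $N^{O(1)}$.
\end{proof}

\section{Conclusion}

We have shown that the leading positions of an unknown row space can be sorted by a walk
of logarithmic length with a bounded number of choices per step. This gives explicit
lossless rank dispersers of size $k\,r^{O(1)}$ over every field
(Theorem~\ref{thm:main}). It also gives universal sets and strong blocking sets whose
sizes are optimal up to a polynomial in $r$ and $s$, respectively. The argument avoids
the usual bound on the field size because it never needs a determinant to be non-zero at
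a point of the base field. The walk uses only the subadditivity of rank and the fact that
monotone maps respect leading positions.

Two questions remain. First, our exponent is very large, and the optimal size $O(rk)$ is
still out of reach for explicit constructions over $\F_2$. Second, we guarantee one good
matrix for each subspace. A rank \emph{extractor} asks for many, ideally a constant
fraction of the list. Our analysis does not give this, since each of the logarithmically
many steps may fail for a constant fraction of the choices.

\end{document}
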